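\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Rem}[Th]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\sgn}{sgn}

\title[Zygmund's problem for groups of dilations]{Zygmund's problem for maximal functions and singular integrals associated with groups of dilations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $k$-parameter group of diagonal dilations of $\R^n$, we prove that the maximal operator and the singular integrals of Ricci--Stein type have $L^p$ norm $O((p-1)^{-k})$ as $p\to1$. The exponent is optimal and does not depend on $n$. When $k=2$ we characterize, in every dimension, the groups whose maximal operator is of weak type $L\log L$, and we show that the singular integrals associated with these groups satisfy the same endpoint estimate.
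\end{abstract}

\maketitle

\section{Introduction}

Multiparameter harmonic analysis begins with the differentiation theorem of Jessen, Marcinkiewicz and Zygmund \cite{JMZ}. For $s\ge0$ put $\Theta_s(y)=y\log^s(2+y)$. An operator $U$ is said to be of weak type $L(\log L)^s$ when
$$|\{x\in\R^n:\ |Uf(x)|>\alpha\}|\le C\int_{\R^n}\Theta_s(|f|/\alpha),\qquad \alpha>0,$$
for every $f$ in the space $L^\infty_c$ of bounded functions with compact support. The strong maximal operator $M_{\rm str}$, defined by all rectangles with sides parallel to the axes, is of weak type $L(\log L)^{n-1}$, and its $L^p$ norm grows like $(p-1)^{-n}$ as $p\to1$.

Zygmund \cite{Zy} showed that fewer logarithms are needed if some of the sides are required to be equal. He conjectured that, when the sides are increasing functions of $k$ parameters, the maximal operator behaves like the strong maximal operator of $\R^k$. This means weak type $L(\log L)^{k-1}$, which implies that the $L^p$ norm is $O((p-1)^{-k})$. C\'ordoba \cite{Co} proved the conjecture for the sides $(s,t,\phi(s,t))$ in $\R^3$, the model case being the Zygmund dilations $(s,t,st)$. Soria \cite{So} disproved the general statement, and further counterexamples were given by Rey \cite{Re}. These examples are built from irregular functions of the parameters. They leave open the case in which the rectangles are generated by a group of dilations, such as $(s,t,st,st^2)$ on $\R^4$, or $x_{ij}\mapsto s_is_jx_{ij}$ on the symmetric matrices of order $k$.

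Singular integrals associated with such groups were introduced by Ricci and Stein \cite{RS}, who proved their $L^p$ boundedness. For the Zygmund dilations, weighted inequalities and their consequences for the growth of $L^p$ norms were studied by R. Fefferman and Pipher \cite{FP}; see also \cite{HLMV}. Here too one may ask whether the behaviour near $L^1$ is governed by the number of parameters or by the dimension. In this paper we answer this question for the $L^p$ norms and all groups of diagonal dilations, and for the weak type estimate when the group has two parameters.

We need some definitions in order to state the results. Let $\Lambda=(\lambda_1,\dots,\lambda_n)$ be a family of real linear forms which spans the dual of $\R^k$. We consider the dilations
$$\delta_tx=(2^{\lambda_1(t)}x_1,\dots,2^{\lambda_n(t)}x_n),\qquad t\in\R^k,\ x\in\R^n,$$
and the maximal operator
$$M_\Lambda f(x)=\sup_{t\in\R^k}2^{-n}\int_{[-1,1]^n}|f(x-\delta_ty)|\,dy .$$
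We call $\Lambda$ \emph{monotone} if there exists $t^*\ne0$ such that $\lambda_i(t^*)\ge0$ for every $i$. This is the case under Zygmund's hypothesis that the sides increase with the parameters. It is also the case whenever the group contains an expansive matrix.

The first theorem says that the $L^p$ estimate predicted by Zygmund's conjecture holds for every group, monotone or not. We write $p'=p/(p-1)$.

\begin{Th}\label{Th1}
For every $\Lambda$ there exists $C>0$ such that
$$C^{-1}(p')^k\le\|M_\Lambda\|_{L^p(\R^n)\to L^p(\R^n)}\le C(p')^k,\qquad1<p<\infty .$$
Moreover, $U=M_\Lambda$ satisfies
\begin{equation}\label{yano}
\int_{\{|Uf|>\alpha\}}|Uf|\le C\alpha\int_{\R^n}\Theta_k(|f|/\alpha),\qquad\alpha>0,\ f\in L^\infty_c .
\end{equation}
In particular $M_\Lambda$ is of weak type $L(\log L)^k$. It is never of weak type $L(\log L)^s$ with $s<k-1$ and, if $\Lambda$ is not monotone, it is not of weak type $L(\log L)^s$ for any $s<k$.
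\end{Th}

For the symmetric matrices of order $k$, for instance, the exponent is $k$, whereas comparison with $M_{\rm str}$ gives $k(k+1)/2$. Next we obtain the weak type form of the conjecture for two-parameter groups in any dimension.

\begin{Th}\label{Th2}
Assume that $k\le2$ or that $n\le k+1$. Then $M_\Lambda$ is of weak type $L(\log L)^{k-1}$ if and only if $\Lambda$ is monotone.
\end{Th}

For a function $\psi$ put $\psi_t(x)=(\det\delta_t)^{-1}\psi(\delta_t^{-1}x)$. By a \emph{singular integral associated with $\Lambda$} we mean an operator
$$Tf=\sum_{t\in\Z^k}(\psi^t)_t*f,$$
where $\{\psi^t\}_{t\in\Z^k}$ is a bounded family in the Schwartz class such that
\begin{equation}\label{canc}
\widehat{\psi^t}(\xi)=0\quad\text{whenever $\{\lambda_i:\xi_i\ne0\}$ does not span the dual of $\R^k$.}
\end{equation}
The series converges in $L^2$ for every $f\in L^2$ (see Section 6). These are smooth kernels of the type considered in \cite{RS}. For the Zygmund dilations, \eqref{canc} says that the integral of $\psi^t$ in any two of the three variables vanishes.

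\begin{Th}\label{Th3}
Let $T$ be a singular integral associated with $\Lambda$.
\begin{enumerate}
\item[(i)] $\|T\|_{L^p(\R^n)\to L^p(\R^n)}\le C\max\{p,p'\}^k$ for $1<p<\infty$, and $U=T$ satisfies \eqref{yano}.
\item[(ii)] If $\Lambda$ is monotone, and $k\le2$ or $n\le k+1$, then $T$ is of weak type $L(\log L)^{k-1}$.
\end{enumerate}
For every $\Lambda$ there is such an operator whose $L^p$ norm is comparable to $\max\{p,p'\}^k$ and which is not of weak type $L(\log L)^s$ for any $s<k-1$.
\end{Th}

Thus the singular integrals associated with the Zygmund dilations of $\R^3$ satisfy the same endpoint inequality as C\'ordoba's maximal operator.

Our approach has points in common with the treatment of anisotropic Hardy--Lorentz spaces by Almeida, Betancor and Rodr\'{\i}guez-Mesa \cite{ABR}, where the group is generated by one expansive matrix. In \cite{ABR} operators are estimated through a Hardy space modelled on the target lattice. Functions are decomposed along level sets, a procedure which does not deteriorate at $p=1$, and lattice estimates are extrapolated from weighted ones by means of weights produced by the maximal operator. Both steps have analogues here. The role of the Hardy quasinorm is played by the size of a square function $Sf$ adapted to $\Lambda$. The decomposition along level sets, in the form given for product spaces by Chang and Fefferman \cite{CF}, bounds our operators by $Sf$ uniformly near $p=1$. All the growth in $p$ then comes from one weighted inequality for $S$, valid for arbitrary weights.

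The closest work on the maximal operator is the recent paper of Martikainen \cite{Ma} on Zygmund's conjecture. There a product inequality between maximal and square functions is combined with H\"older's inequality and with the square functions obtained by omitting one coordinate. The scheme of Section 4 is of the same kind, and we claim no novelty for the maximal estimates when $n\le k+1$. What allows us to omit any number $n-k$ of coordinates is the decomposition of a polyhedron into signed cones due to Lawrence \cite{La} and Varchenko \cite{Va}, which we turn into an identity between dyadic operators. To our knowledge the upper bounds in Theorems \ref{Th1} and \ref{Th2} are new for general groups with $n\ge k+2$, and Theorem \ref{Th3}(ii) is new already for the Zygmund dilations.

\begin{Rem}\label{open}
For monotone $\Lambda$ with $k\ge3$ and $n\ge k+2$ we determine the growth of the $L^p$ norms, but not the best weak type exponent. Theorem \ref{Th1} only places it between $k-1$ and $k$.
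\end{Rem}

Section 2 contains the polyhedral identity, and Section 3 the decomposition along level sets. Theorems \ref{Th1}, \ref{Th2} and \ref{Th3} are proved in Sections 4, 5 and 6. The letter $C$ stands for positive constants which depend only on $\Lambda$ and, in Section 6, on finitely many Schwartz seminorms of the family $\{\psi^t\}$. It is enough to consider real functions $f$, and we do so.

\section{Dyadic operators and a polyhedral identity}

We use the two dyadic grids $\{2^j([0,1)+l+(-1)^j\varsigma):j,l\in\Z\}$, $\varsigma\in\{0,1/3\}$, and we fix one of them in each coordinate. Let $E^i_j$ be the operator which averages in the variable $x_i$ over the dyadic intervals of length $2^j$, and let $\Delta^i_j=E^i_{j-1}-E^i_j$. For $A\subset\{1,\dots,n\}$ and $j\in\Z^A$ we write $E^A_j=\prod_{i\in A}E^i_{j_i}$ and $\Delta^A_j=\prod_{i\in A}\Delta^i_{j_i}$. The superscript is omitted when $A=\{1,\dots,n\}$. The operators $\Delta_a$, $a\in\Z^n$, are mutually orthogonal projections of $L^2$ whose sum is the identity, and $E^i_j=\sum_{l>j}\Delta^i_l$.

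We say that $c\in\R^n$ is \emph{generic} if, for every $t\in\R^k$, the forms $\lambda_i$ with $\lambda_i(t)+c_i\in\Z$ constitute a linearly independent family. Fixing one linear relation for each dependent subfamily, we see that the nongeneric vectors lie in a countable union of hyperplanes. If $c$ is generic, so is $c+\mu$ for $\mu\in\Z^n$. We fix a generic $c$ and define
$$m_i(t)=\lfloor\lambda_i(t)+c_i\rfloor,\qquad P_t=E_{m(t)},\qquad \cM f=\sup_{t\in\R^k}P_t|f| .$$
\emph{The constants in our estimates for $\cM$, and for the square function $S$ below, depend neither on $c$ nor on the grids.}

An interval of length less than $2^j/3$ is contained in an interval of length $2^j$ of one of the two grids. Hence, if $c\in[4,5]^n$,
\begin{equation}\label{third}
M_\Lambda f\le C\sum\cM f,
\end{equation}
where the sum runs over the $2^n$ choices of grids.

A set $B\subset\{1,\dots,n\}$ is called a \emph{basis} if $(\lambda_i)_{i\in B}$ is a basis of the dual of $\R^k$. Given a basis $B$ and $j\in\Z^B$, let $t(B,j)$ be the solution of $\lambda_i(t)+c_i=j_i$, $i\in B$. We define
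$$D^B_j=\Delta^B_j\prod_{i\notin B}E^i_{m_i(t(B,j))},\qquad Sf=\Big(\sum_{B}\sum_{j\in\Z^B}|D^B_jf|^2\Big)^{1/2}.$$
For fixed $B$ the $D^B_j$ are mutually orthogonal projections. The function $|D^B_jf|$ is constant on each dyadic rectangle with sides $2^{m_i(t(B,j))}$, and $|D^B_jf|\le P_{t(B,j)}|f|$.

Our aim is to recover $P_t$ from the $D^B_j$. Let $\Gamma$ be the open convex cone of the forms $\sum_ir_i\lambda_i$ with all $r_i>0$. For a basis $B$ we write $\ell=\sum_{i\in B}\ell^B_i\lambda_i$. We call $\ell\in\Gamma$ \emph{regular} if $\ell_i^B\neq0$ for all $B$ and $i\in B$. The following lemma is the Lawrence--Varchenko formula. We include a proof because our polyhedra may be unbounded or empty.

\begin{Lem}\label{LV}
Let $h\in\R^n$ be such that, for every $v\in\R^k$, the forms $\lambda_i$ with $\lambda_i(v)=h_i$ are linearly independent. Put $\Pi=\{v:\lambda_i(v)\le h_i,\ 1\le i\le n\}$, and let $v_B$ be the solution of $\lambda_i(v)=h_i$, $i\in B$. If $\ell\in\Gamma$ is regular and $\lambda_i(t)\ne h_i$ for all $i$, then
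\begin{equation}\label{LVeq}
\chi_\Pi(t)=\sum_{B:\,v_B\in\Pi}\ \prod_{i\in B}\sgn(\ell^B_i)\,\chi_{(0,\infty)}\big(\ell_i^B(h_i-\lambda_i(t))\big).
\end{equation}
\end{Lem}

\begin{proof}
After a translation we may suppose that $t=0$. The right hand side is then
$$\Sigma(\ell)=\sum_{B:\,v_B\in\Pi}\ \prod_{i\in B}\sgn(h_i)\,\chi_{(0,\infty)}(h_i\ell^B_i).$$
We first show that $\Sigma$ is constant. It is locally constant outside the finitely many hyperplanes spanned by the forms. So it suffices to cross one such hyperplane $H=\{\ell:\ell(e)=0\}$, $e\ne0$, at a point $\ell_0\in\Gamma$ which lies on no other.

The only terms that can change are those with $B=A\cup\{i\}$, where $(\lambda_a)_{a\in A}$ is a basis of $H$ and $\lambda_i(e)\ne0$. Near $\ell_0$, the factors indexed by $A$ are constant and do not depend on $i$. Since $\ell^B_i=\ell(e)/\lambda_i(e)$, the remaining factor increases by $\sgn\lambda_i(e)$ when $\ell(e)$ passes from negative to positive values. It is therefore enough to see that, for each $A$,
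\begin{equation}\label{edge}
\sum_{i:\,v_{A\cup\{i\}}\in\Pi}\sgn\lambda_i(e)=0 .
\end{equation}
As $\ell_0\in\Gamma$ and $\ell_0(e)=0$, the numbers $\lambda_i(e)$ take both signs. Hence the line $\{v:\lambda_a(v)=h_a,\ a\in A\}$, which has direction $e$, meets $\Pi$ in a compact segment or not at all. The points $v_{A\cup\{i\}}$ are distinct by the hypothesis on $h$, and those which belong to $\Pi$ are the ends of the segment. One end has $\lambda_i(e)>0$ and the other has $\lambda_i(e)<0$. This proves \eqref{edge}.

Suppose that $h_{i_0}<0$ for some $i_0$. Every basis which contributes to $\Sigma(\ell)$ satisfies $\ell(v_B)=\sum_{i\in B}h_i\ell_i^B>0$. On the other hand, $\lambda_{i_0}(v_B)<0$ whenever $v_B\in\Pi$. Taking a regular $\ell$ close to $\lambda_{i_0}\in\overline\Gamma$ we get $\Sigma=0$.

If $h_i>0$ for all $i$, then $\Sigma(\ell)$ is the number of bases with $v_B\in\Pi$ and $\ell_i^B>0$ for every $i\in B$. For such a basis $v_B$ is the only point of $\Pi$ where $\ell$ is maximal, so there is at most one. The polyhedron $\Pi$ is nonempty and contains no line, and $\ell$ is bounded above on it. Thus $\ell$ attains its maximum at a vertex $v_B$. Only the constraints in $B$ are active there, so $\ell^B_i>0$ for $i\in B$. Hence $\Sigma=1$.
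\end{proof}

We fix a regular $\ell$ and put $\varepsilon_B=\prod_{i\in B}\sgn\ell_i^B$. For $z\in\Z^n$ let $O_B(z)$ be the set of those $j\in\Z^B$ such that $j_i>z_i$ when $\ell^B_i>0$, and $j_i\le z_i$ when $\ell_i^B<0$.

\begin{Prop}\label{identity}
For every $t\in\R^k$ and $f\in L^2$,
$$P_tf=\sum_B\varepsilon_B\sum_{j\in O_B(m(t))}D^B_jf .$$
\end{Prop}

\begin{proof}
The forms with $\lambda_i(t)+c_i\in\Z$ are independent, so we can move $t$ slightly in a direction which increases all of them. This does not alter $m(t)$. We may thus assume that no $\lambda_i(t)+c_i$ is an integer.

It suffices to treat $f=\Delta_af$, with $a\in\Z^n$. The vector $h=a-c$ satisfies the hypotheses of Lemma \ref{LV}, and $P_tf=\chi_\Pi(t)f$. Moreover, $D^B_jf=f$ if $j=a|_B$ and $\lambda_i(v_B)<h_i$ for all $i\notin B$, while $D^B_jf=0$ otherwise. These inequalities are equivalent to $v_B\in\Pi$, because $c$ is generic. Finally, $a|_B\in O_B(m(t))$ exactly when $\ell^B_i(h_i-\lambda_i(t))>0$ for every $i\in B$. The identity is therefore \eqref{LVeq}.
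\end{proof}

\section{A Calder\'on-Zygmund decomposition for families of rectangles}

For $G\ge0$ and $\beta>0$ we set
$$\cN(G,\beta)=\int_{\R^n}\min\{G/\beta,1\}^2=|\{G>\beta\}|+\beta^{-2}\int_{\{G\le\beta\}}G^2 .$$
Note that $\cN(G_1+G_2,\beta)\le2\cN(G_1,\beta)+2\cN(G_2,\beta)$ and that
\begin{equation}\label{layer}
p\int_0^\infty\beta^{p-1}\cN(G,\beta)\,d\beta=\frac2{2-p}\|G\|_p^p\le4\|G\|_p^p,\qquad1\le p\le3/2 .
\end{equation}
The next lemma is the argument of \cite{CF}, with the dependence on the parameters made explicit.

\begin{Lem}\label{CZ}
Let $\cR$ be a family of dyadic rectangles, and let $a_R\geq0$, $R\in\cR$, be such that $G=(\sum_Ra_R^2\chi_R)^{1/2}\in L^2$. Let $\kappa_1,\dots,\kappa_n\ge1$ and $\kappa=\kappa_1\cdots\kappa_n$. Denote by $R^*$ the rectangle concentric with $R$ whose $i$-th side is $\kappa_i$ times as long. Suppose that $\sigma>0$ and that to each $\cG\subset\cR$ there corresponds a function $u_\cG$ such that
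\begin{enumerate}
\item[(a)] $\|u_\cG\|_2^2\le\sigma^2\sum_{R\in\cG}a_R^2|R|$;
\item[(b)] $u_\cG=u_\cR$ almost everywhere outside $\bigcup_{R\in\cR\setminus\cG}R^*$.
\end{enumerate}
Then, for $\beta>0$ and $1\le p\le3/2$,
$$|\{|u_\cR|>\sigma\kappa^{-1/2}\beta\}|\le C\kappa\,\cN(G,\beta),\qquad\|u_\cR\|_p\le C\sigma\kappa^{1/2}\|G\|_p .$$
\end{Lem}

\begin{proof}
Let $\Omega=\{G>\beta\}$ and $\cG=\{R\in\cR:|R\cap\Omega|\le|R|/2\}$. The remaining rectangles are contained in $\{M_{\rm str}\chi_\Omega>1/2\}$. This set has measure at most $C|\Omega|$, because $M_{\rm str}$ is bounded on $L^2$.

If every interval of a countable family is enlarged about its centre by a factor $\kappa_i$, the measure of the union is multiplied by at most $\kappa_i$. Indeed, the intervals may be taken open, and each enlarged interval lies in the enlargement of a component of the union. Applying this in one coordinate at a time we get $|\bigcup_{R\notin\cG}R^*|\le C\kappa|\Omega|$.

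On the other hand,
$$\|u_\cG\|_2^2\le2\sigma^2\sum_{R\in\cG}a_R^2|R\setminus\Omega|\le2\sigma^2\int_{\{G\le\beta\}}G^2 .$$
The first estimate follows from (b) and Chebyshev's inequality. By \eqref{layer} it implies $\|u_\cR\|_p\le C\sigma\kappa^{1/p-1/2}\|G\|_p$, which gives the second.
\end{proof}

\begin{Prop}\label{MS}
There exists $C_0\ge1$ such that, for $0\le f\in L^2$, $\beta>0$ and $1\le p\le3/2$,
$$|\{\cM f>\beta\}|\le C_0\,\cN(Sf,\beta),\qquad\|\cM f\|_p\le4C_0\|Sf\|_p .$$
\end{Prop}

\begin{proof}
Fix a basis $B$. Let $\cR_j$ be the family of dyadic rectangles with sides $2^{m_i(t(B,j))}$, and let $\cR=\bigcup_j\cR_j$. For $R\in\cR_j$ let $a_R$ be the value of $|D^B_jf|$ on $R$. Then $G\le Sf$. Given $\cG\subset\cR$ we put
$$g_j=\sum_{R\in\cG\cap\cR_j}\chi_RD^B_jf,\qquad g=\sum_jg_j,\qquad u_\cG=\sup_{z\in\Z^n}\Big|\sum_{j\in O_B(z)}g_j\Big| .$$
We have $g_j=\Delta^B_jg$, so that $\|g\|_2^2=\sum_{R\in\cG}a_R^2|R|$ and
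$$\sum_{j\in O_B(z)}g_j=\prod_{\ell^B_i>0}E^i_{z_i}\prod_{\ell^B_i<0}(I-E^i_{z_i})\,g .$$
Thus $u_\cG\le\prod_{i\in B}(I+M_i)|g|$, where $M_i$ is the dyadic maximal operator in $x_i$. Lemma \ref{CZ} applies with $\sigma=3^k$ and $\kappa=1$. By Proposition \ref{identity}, $\cM f$ is at most the sum over $B$ of the functions $u_\cR$. Since $\cN(Sf,\beta/K)\le K^2\cN(Sf,\beta)$ for $K\ge1$, the first inequality follows. The second one is a consequence of \eqref{layer}.
\end{proof}

\section{Weighted inequalities and $L^p$ estimates (proof of Theorem \ref{Th1})}

Let $J$ be $(0,\infty)$ or a closed half-line contained in $[0,\infty)$, and let $\omega\in C^2(J)$ be positive. For real $g\in L^2\cap L^\infty$, and for measurable $w$ with values in a compact subset of $J$, we define
$$\cE_\omega(g,w)=\int_{\R^n}\frac{g^2}{\omega(w)} .$$
When $\omega''<0$ we also define the nonincreasing function
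$$\varrho_\omega(y)=\inf_{z\in J,\ z\le2y}\ \frac{-\omega''(z)}{2\omega'(z)^2-\omega(z)\omega''(z)},\qquad y\in J.$$

\begin{Lem}\label{convex}
Assume that $\omega''<0$. For $g$ and $w$ as above, $1\le i\le n$ and $j\in\Z$,
\begin{enumerate}
\item[(a)] $\cE_\omega(E^i_jg,E^i_jw)\le\cE_\omega(g,w)$;
\item[(b)] $\int|\Delta^i_jg|^2\varrho_\omega(E^i_jw)\le\cE_\omega(E^i_{j-1}g,E^i_{j-1}w)-\cE_\omega(E^i_jg,E^i_jw)$;
\item[(c)] $\sum_{j\in\Z}\int|\Delta^i_jg|^2\varrho_\omega(E^i_jw)\le\cE_\omega(g,w)$.
\end{enumerate}
\end{Lem}

\begin{proof}
The second derivative of $\Psi(x,y)=x^2/\omega(y)$ in the direction $(d,\eta)$ is
$$\frac{2d^2}{\omega}-\frac{4\omega'}{\omega^2}\,d\,x\eta+\frac{2\omega'^2-\omega\omega''}{\omega^3}(x\eta)^2\ \ge\ \frac{-2\omega''}{2\omega'^2-\omega\omega''}\,d^2,$$
as one sees by minimizing in $x\eta$. So $\Psi$ is convex, and (a) is Jensen's inequality.

If $y\pm\eta\in J$, then $y+s\eta\le2y$ for $|s|\le1$. Hence $\varphi(s)=\Psi(x+sd,y+s\eta)$ satisfies
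$$\frac{\varphi(1)+\varphi(-1)}2-\varphi(0)=\frac12\int_{-1}^1(1-|s|)\varphi''(s)\,ds\ge\varrho_\omega(y)\,d^2 .$$
We apply this to the averages of $(g,w)$ over the two halves of each dyadic interval of length $2^j$, and integrate. This gives (b). The sum in (c) then telescopes, and it is estimated by (a).
\end{proof}

The point of the next estimate is that the averages in the $n-k$ variables outside $B$ cost nothing.

\begin{Prop}\label{weighted}
Let $1<p\le3/2$ and $f\in L^\infty_c$. For every weight $w$ which is bounded above and away from zero,
$$\int_{\R^n}(Sf)^2(\cM w)^{p-2}\le\frac C{(p-1)^k}\int_{\R^n}f^2w^{p-2},$$
with $C$ independent of $w$ and $p$.
\end{Prop}

\begin{proof}
Take $\omega(y)=y^{2-p}$ on $(0,\infty)$. Then $\varrho_\omega(y)=\frac{p-1}{3-p}(2y)^{p-2}\ge\frac{p-1}{4\omega(y)}$. Fix a basis $B$. We use Lemma \ref{convex}(a) in the variables outside $B$, and then Lemma \ref{convex}(c) once in each variable of $B$. We obtain
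$$\sum_{j\in\Z^B}\cE_\omega(D^B_jf,P_{t(B,j)}w)\le\sum_{j\in\Z^B}\cE_\omega(\Delta^B_jf,E^B_jw)\le\Big(\frac4{p-1}\Big)^k\cE_\omega(f,w).$$
It only remains to note that $P_{t(B,j)}w\le\cM w$.
\end{proof}

We now extrapolate by choosing the weight in terms of $f$, as in the classical estimate of the Littlewood--Paley $g$-function \cite[Chapter IV]{St}.

\begin{Prop}\label{Lp}
For $1<p\le3/2$ and $f\in L^\infty_c$,
$$\|\cM f\|_p+\|Sf\|_p\le C(p-1)^{-k}\|f\|_p .$$
\end{Prop}

\begin{proof}
We apply Proposition \ref{weighted} to $w=|f|+\eta$ and let $\eta\downarrow0$. Since $Sf$ vanishes where $\cM f$ does, H\"older's inequality gives
\begin{equation}\label{holder}
\|Sf\|_p^2\le\|\cM f\|_p^{2-p}\int_{\{\cM f>0\}}(Sf)^2(\cM f)^{p-2}\le\frac{C}{(p-1)^k}\|f\|_p^p\,\|\cM f\|_p^{2-p}.
\end{equation}
To estimate $\cM f$ we may assume that $f\ge0$. We know that $\|\cM f\|_p\le\|M_{\rm str}f\|_p<\infty$. Hence \eqref{holder} and Proposition \ref{MS} yield $\|\cM f\|_p^p\le C(p-1)^{-k}\|f\|_p^p$. Inserting this in \eqref{holder}, now for $f$ of either sign, we get $\|Sf\|_p\le C(p-1)^{-k/p}\|f\|_p$.
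\end{proof}

All the lower bounds come from one example.

\begin{Lem}\label{example}
Fix $\gamma_1,\dots,\gamma_n\in(0,1]$. For every large integer $N$ there are a bounded set $Z$ of positive measure, a set $\mathcal T\subset\{t\in\Z^k:\max_i|\lambda_i(t)|\le N/2\}$ with at least $N^k/C$ elements, and pairwise disjoint sets $Z_t$, $t\in\mathcal T$, such that
$$M_\Lambda\chi_Z\ge\frac{|Z|}{C|Z_t|}\ \text{ on }Z_t,\qquad\Big|\log_2\frac{|Z_t|}{|Z|}-\sum_{i=1}^n\gamma_i(\lambda_i(t)+N)\Big|\le C .$$
Here $C$ may also depend on the $\gamma_i$.
\end{Lem}

\begin{proof}
Let $I_i$ be the set of integers $l\in[-N,N)$ with $\lfloor\gamma_i(l+1)\rfloor>\lfloor\gamma_il\rfloor$. Any $q$ consecutive integers of $[-N,N)$ contain $\gamma_iq$ elements of $I_i$, up to an error of $1$. Let $Z$ be the set of $x\in[0,2^N)^n$ such that the binary digit of $2^l$ in $x_i$ is $0$ for all $i$ and $l\in I_i$.

Let $\mathcal T=\{t\in L\Z^k:\max_i|\lambda_i(t)|\le N/2\}$, where $L$ is a large integer. For $t\in\mathcal T$ put $z_i=\lfloor\lambda_i(t)\rfloor$. Let $q_i$ be the number of elements of $I_i$ smaller than $z_i$, and let $l_i(t)$ be the largest of them. Then $|q_i-\gamma_i(\lambda_i(t)+N)|\le2$ and $|l_i(t)-\lambda_i(t)|\le C$.

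Define $Z_t$ as the set of $x\in[0,2^N)^n$ such that, for each $i$, the largest $l\in I_i$ for which the digit of $2^l$ in $x_i$ equals $1$ is $l_i(t)$. These sets are disjoint if $L$ is large enough, independently of $N$. We have $|Z_t|=|Z|\prod_i2^{q_i-1}$. Using the standard grids, on $Z_t$ we have $4^nM_\Lambda\chi_Z\ge E_z\chi_Z=\prod_i2^{-q_i}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1}]
For $p\le3/2$ the upper bound follows from \eqref{third}, Proposition \ref{Lp} and monotone convergence. For $p>3/2$ it follows from $M_\Lambda\le M_{\rm str}$.

We deduce \eqref{yano} by Yano's argument \cite{Ya}. By homogeneity we take $\alpha=4$. Let $f_0=f\chi_{\{|f|\le1\}}$, let $f_r=f\chi_{\{2^{r-1}<|f|\le2^r\}}$ for $r\ge1$, and put $p_r=1+1/(r+2)$. Since $y\le2^{-r}+2y^{p_r}$ for $y\ge0$, we have $|Uf|\le2+2\sum_r|Uf_r|^{p_r}$. Therefore
$$\int_{\{|Uf|>4\}}|Uf|\le4\sum_r\|Uf_r\|_{p_r}^{p_r}\le C\sum_r(r+2)^k\|f_r\|_1\le C\int\Theta_k(|f|).$$

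We turn to the lower bounds. In Lemma \ref{example} all the ratios $|Z_t|/|Z|$ lie between $C^{-1}$ and $C2^{2nN}$. Thus, for $p\le2$,
$$\|M_\Lambda\chi_Z\|_p^p\ge C^{-1}N^k2^{-2nN(p-1)}|Z| .$$
Choosing $N$ comparable to $p'$ we obtain the lower bound for $p$ close to $1$. For the other $p$ it is enough to note that the norm is at least $1$.

Suppose that $M_\Lambda$ is of weak type $L(\log L)^s$, and that $K$ of the ratios are comparable to the same number $v$. Testing on $\chi_Z$ at the height $1/(Cv)$ gives $Kv|Z|\le CN^sv|Z|$, with $C$ independent of $N$. By the pigeonhole principle we can always take $K\ge N^{k-1}/C$, and so $s\ge k-1$.

If $\Lambda$ is not monotone, the open convex cone $\Gamma$ contains $0$, since otherwise a separating vector would serve as $t^*$. Hence we can choose $\gamma_i\in(0,1]$ with $\sum_i\gamma_i\lambda_i=0$. All the ratios are then comparable, so that $K\ge N^k/C$ and $s\ge k$.
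\end{proof}

\section{Endpoint estimates (proof of Theorem \ref{Th2})}

The necessity of monotonicity is contained in Theorem \ref{Th1}. For the sufficiency we replace Proposition \ref{weighted} by an estimate at a single height.

\begin{Prop}\label{height}
Assume that $\Lambda$ is monotone, and that $k\le2$ or $n\le k+1$. Then
$$\int_{\{\cM f\le1\}}(Sf)^2\le C\int_{\R^n}\Theta_{k-1}(f),\qquad0\le f\in L^\infty_c .$$
\end{Prop}

We distinguish two cases. In both of them we use the function
$$\omega(y)=1+y+\sqrt{1+y},\qquad y\in[0,\infty).$$
It satisfies $\omega''<0$, and $\varrho_\omega\ge\varrho_\omega(2)>0$ on $[0,2]$. We write
$$X^B_j=\int_{\{P_{t(B,j)}f\le1\}}|D^B_jf|^2,$$
and it suffices to estimate $\sum_B\sum_jX^B_j$.

\subsection{Proof of Proposition \ref{height} when $k=2$}

Let $F$ be given by $F(0)=F'(0)=0$ and $F''=1/\omega$. Then $0\le F(y)\le\min\{y^2,\Theta_1(y)\}$. The concavity of $1/F''$ is the condition under which Lata{\l}a and Oleszkiewicz \cite{LO} tensorize entropy functionals; we need a quantitative form of this property. Put
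$$\Phi(m)=\int_{\R^n}F(E_mf),\qquad m\in\Z^n,$$
and let $\mathbf 1_i$ be the $i$-th unit vector of $\Z^n$. For a basis $B=\{a,b\}$, $j\in\Z^B$ and $m=m(t(B,j))$, we define
$$Y^B_j=\Phi(m-\mathbf 1_a-\mathbf 1_b)-\Phi(m-\mathbf 1_a)-\Phi(m-\mathbf 1_b)+\Phi(m).$$
It is essential that this expression is symmetric in $a$ and $b$.

Fix $a$ with $\lambda_a\ne0$, fix $l\in\Z$, and consider the line $L=\{t:\lambda_a(t)+c_a=l\}$. For $t\in L$ and $0\le s\le1$ put
$$g=\Delta^a_lf,\qquad w_s=(1-s)E^a_lf+sE^a_{l-1}f,\qquad Q_t=\prod_{i\ne a}E^i_{m_i(t)} .$$
Since $\int F'(P_tf)\,Q_tg=0$, Taylor's formula gives
\begin{equation}\label{taylor}
\varphi(t):=\Phi(m(t)-\mathbf 1_a)-\Phi(m(t))=\int_0^1(1-s)\,\cE_\omega(Q_tg,Q_tw_s)\,ds .
\end{equation}
By Lemma \ref{convex}(a) and the same formula without $Q_t$,
\begin{equation}\label{phibound}
0\le\varphi(t)\le d_l:=\int F(E^a_{l-1}f)-\int F(E^a_lf).
\end{equation}
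Also, $\sum_ld_l\le\int F(f)$ by Jensen's inequality.

The function $\varphi$ is a step function on $L$. Its jumps occur at the points $t(B,j)$ with $B=\{a,b\}$ a basis and $j_a=l$. These points form a discrete set, and they are distinct because $c$ is generic. When $t=t(B,j)$ is crossed in the direction in which $\lambda_b$ increases, only $m_b$ changes, from $j_b-1$ to $j_b$, and $\varphi$ decreases by $Y^B_j$. We compute this jump from \eqref{taylor} and apply Lemma \ref{convex}(b) in the variable $x_b$. Since $Q_tw_s\le2P_tf$, we get
\begin{equation}\label{positive}
Y^B_j\ge\int_0^1(1-s)\int_{\R^n}|D^B_jf|^2\varrho_\omega(Q_tw_s)\,dx\,ds\ge\frac{\varrho_\omega(2)}2X^B_j\ge0 .
\end{equation}

Let $Y_{ab}=\sum_jY^{\{a,b\}}_j\in[0,\infty]$ if $\{a,b\}$ is a basis, and $Y_{ab}=0$ otherwise. Let $e\neq0$ satisfy $\lambda_a(e)=0$. We travel along a bounded segment of $L$ in the direction $e$. By \eqref{phibound}, the total decrease of $\varphi$ exceeds its total increase by at most $d_l$. Letting the segment exhaust $L$ and summing in $l$, we obtain
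\begin{equation}\label{balance}
\sum_{b:\,\lambda_b(e)>0}Y_{ab}\le\int F(f)+\sum_{b:\,\lambda_b(e)<0}Y_{ab}.
\end{equation}

We now order the forms by slope, much as one does when levels in arrangements of lines are estimated through concave chains \cite{AACS}. As $\Lambda$ is monotone, after a rotation of $\R^2$ the nonzero forms are $\lambda_i=|\lambda_i|(\cos\vartheta_i,\sin\vartheta_i)$ with $0\le\vartheta_i\le\pi$. We take $e=(-\sin\vartheta_a,\cos\vartheta_a)$. If $\{a,b\}$ is a basis, then $\lambda_b(e)=|\lambda_b|\sin(\vartheta_b-\vartheta_a)$ has the sign of $\vartheta_b-\vartheta_a$. Put $Y_a=\sum_{b:\,\vartheta_b>\vartheta_a}Y_{ab}$. From \eqref{balance} and $Y_{ab}=Y_{ba}$ we deduce that
$$Y_a\le\int F(f)+\sum_{b:\,\vartheta_b<\vartheta_a}Y_b .$$
Induction on the angle gives $\sum_aY_a\le2^n\int F(f)$. In view of \eqref{positive}, this proves the proposition for $k=2$. \qed

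\subsection{Proof of Proposition \ref{height} when $k=1$ or $n\le k+1$}

Fix a basis $B$. We claim that there are $b\in B$ and $e\in\R^k$ such that, with $A=B\setminus\{b\}$,
$$\lambda_b(e)=1,\qquad\lambda_i(e)=0\ \ (i\in A),\qquad\lambda_i(e)\ge0\ \ (i\notin B).$$
This is clear if $n=k$, and if $k=1$ we take a positive multiple of $t^*$. If $n=k+1$, we write the form not in $B$ as $\sum_{i\in B}r_i\lambda_i$. Evaluation at $t^*$ shows that $r_b\ge0$ for some $b$, and this $b$ works.

Fix $j\in\Z^A$. For $l\in\Z$ let $t_l=t(B,(j,l))$, so that $t_l=t_{l-1}+e$. Put
$$g=\Delta^A_jf,\qquad w=E^A_jf,\qquad Q'_l=\prod_{i\notin B}E^i_{m_i(t_l)},\qquad Q_l=E^b_lQ'_l .$$
Then $D^B_{(j,l)}f=\Delta^b_lQ_l'g$ and $P_{t_l}f=Q_lw$. The numbers $m_i(t_l)$ are nondecreasing in $l$, whence $E^b_{l-1}Q'_l=Q'_lQ_{l-1}$. By parts (b) and (a) of Lemma \ref{convex},
$$\varrho_\omega(2)X^B_{(j,l)}\le\cE_\omega(Q_{l-1}g,Q_{l-1}w)-\cE_\omega(Q_lg,Q_lw).$$
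Summing in $l$ and $j$, and putting $y_0=\exp(2k+2)$, we arrive at
\begin{equation}\label{facet}
\sum_{j,l}X^B_{(j,l)}\le C\sum_{j\in\Z^A}\int_{\R^n}\frac{|\Delta^A_jf|^2}{E^A_j(y_0+f)} .
\end{equation}

Let $\omega_s(y)=y\log^{-s}y$ on $[y_0,\infty)$. For $1\le s\le k$ we have $0<\omega_s'(y)\le\log^{-s}y$ and
$$-\omega_s''(y)=\frac{s}{y\log^{s+1}y}\Big(1-\frac{s+1}{\log y}\Big)\ge\frac1{2y\log^{s+1}y},\qquad2\omega_s'^2-\omega_s\omega_s''\le3\log^{-2s}y .$$
It follows that $\varrho_{\omega_s}\ge1/(12\,\omega_{s-1})$. We apply Lemma \ref{convex}(c) in the $k-1$ variables of $A$, successively with $\omega_1,\dots,\omega_{k-1}$. The right hand side of \eqref{facet} is then at most $C\cE_{\omega_{k-1}}(f,y_0+f)\le C\int\Theta_{k-1}(f)$. \qed

\subsection{End of the proof of Theorem \ref{Th2}}

By \eqref{third}, the theorem is a consequence of the following result.

\begin{Prop}\label{weak}
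Under the hypotheses on $\Lambda$ of Proposition \ref{height},
$$|\{\cM f>\beta\}|+\cN(Sf,\beta)\le C\int_{\R^n}\Theta_{k-1}(|f|/\beta),\qquad\beta>0,\ f\in L^\infty_c .$$
\end{Prop}

\begin{proof}
Splitting $f$ into its positive and negative parts, we may assume that $f\ge0$. Let $K=2C_0$, with $C_0$ as in Proposition \ref{MS}. Proposition \ref{height}, applied to $f/(K\beta)$, gives
\begin{equation}\label{Nbound}
\cN(Sf,\beta)\le|\{\cM f>K\beta\}|+C\int\Theta_{k-1}(f/\beta).
\end{equation}
By Proposition \ref{MS},
$$|\{\cM f>\beta\}|\le C_0|\{\cM f>K\beta\}|+C\int\Theta_{k-1}(f/\beta).$$
We iterate this inequality. The set $\{\cM f>K^r\beta\}$ is null for large $r$, because $f$ is bounded, and $\Theta_{k-1}(y/K^r)\le K^{-r}\Theta_{k-1}(y)$. Hence
$$|\{\cM f>\beta\}|\le C\sum_{r\ge0}2^{-r}\int\Theta_{k-1}(f/\beta).$$
Together with \eqref{Nbound} this also gives the estimate for $\cN(Sf,\beta)$.
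\end{proof}

\section{Singular integrals (proof of Theorem \ref{Th3})}

In this section we use the standard grids and a generic $c\in[0,1]^n$. We begin by splitting the kernel.

\begin{Lem}\label{kernel}
The kernel of $T$ can be regrouped as $\sum_B\sum_{r\ge0}\sum_{j\in\Z^B}K^{B,r}_j$, where the terms have the following properties. With $m=m(t(B,j))$ and $\zeta_i=2^{m_i}\xi_i$, the function $K_j^{B,r}$ is supported in $\{x:|x_i|\le C2^{r+m_i},\ 1\le i\le n\}$, and
\begin{equation}\label{Khat}
|\widehat{K^{B,r}_j}(\xi)|\le C2^{-rn}\prod_{i\in B}|\zeta_i|\prod_{i=1}^n(1+|\zeta_i|)^{-3}.
\end{equation}
\end{Lem}

\begin{proof}
Choose $\phi\in C_c^\infty(-1,1)$ with integral $1$, and put $H_i\psi(x)=\phi(x_i)\int_\R\psi\,dx_i$. The $H_i$ are commuting continuous projections of the Schwartz class. If $\{\lambda_i:i\in A\}$ does not span, then $\prod_{i\notin A}H_i\psi^t=0$ by \eqref{canc}.

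Let $1=\sum_{r\ge0}\eta_r$ be a standard smooth dyadic partition of unity, with $\eta_r$ supported in $[-2^r,2^r]^n$ and vanishing on $[-2^{r-2},2^{r-2}]^n$ for $r\ge1$. Then
$$\psi^t=\sum_{A\text{ spanning}}\ \sum_{r\ge0}\ \prod_{i\in A}(I-H_i)\prod_{i\notin A}H_i\,(\eta_r\psi^t).$$
Choosing a basis $B$ inside each spanning set $A$, we write this as $\sum_{B,r}\psi^{t,B,r}$. The function $\psi^{t,B,r}$ is supported in $[-2^r,2^r]^n$ and has integral zero in each variable of $B$. The functions $2^{rn}\psi^{t,B,r}$ form a bounded subset of the Schwartz class. Hence $|\widehat{\psi^{t,B,r}}(\zeta)|$ is bounded by the right hand side of \eqref{Khat}.

We define $K^{B,r}_j$ as the sum of $(\psi^{t,B,r})_t$ over those $t\in\Z^k$ with $m(t)|_B=j$. These points satisfy $|t-t(B,j)|\le C$. So there are at most $C$ of them, and $|\lambda_i(t)-m_i|\le C$ for all $i$. The stated properties follow.
\end{proof}

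This proof also shows that $\sum_t|\widehat{\psi^t}(\delta_t\xi)|\le C$. Thus the series defining $Tf$ converges in $L^2$. By Fatou's lemma we may assume, for the upper bounds, that only finitely many $\psi^t$ are nonzero.

Fix $B$, and let $\nu$ range over the elements of $\Z^n$ with $\nu_i\le0$ for $i\notin B$. For $j\in\Z^B$ and $m=m(t(B,j))$ we define the orthogonal projection $W^\nu_j=\prod_{i=1}^nV_i$, where
$$V_i=\begin{cases}\Delta^i_{m_i+\nu_i},&i\in B,\\ E^i_{m_i},&i\notin B,\ \nu_i=0,\\ \Delta^i_{m_i+\nu_i+1},&i\notin B,\ \nu_i<0.\end{cases}$$
For each $j$ we have $\sum_\nu W_j^\nu=I$. Therefore
\begin{equation}\label{Tsum}
Tf=\sum_{B,r,\nu}T_{B,r,\nu}f,\qquad T_{B,r,\nu}f=\sum_{j\in\Z^B}K^{B,r}_j*W^\nu_jf .
\end{equation}
We write $\nu_i^\pm=\max\{\pm\nu_i,0\}$, $|\nu^\pm|=\sum_i\nu_i^\pm$ and $|\nu|=|\nu^+|+|\nu^-|$.

\begin{Lem}\label{L2}
If $g_j=W^\nu_jg_j$ for every $j\in\Z^B$, then
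$$\Big\|\sum_jK^{B,r}_j*g_j\Big\|_2^2\le\sigma^2\sum_j\|g_j\|_2^2,\qquad\sigma=C2^{-rn-|\nu^-|-|\nu^+|/4}.$$
\end{Lem}

\begin{proof}
Let $\theta(s)=\min\{|s|,|s|^{-1}\}$. Since $\sum_j\prod_{i\in B}\theta(2^{j_i}\xi_i)\le C$, the Cauchy--Schwarz inequality and \eqref{Khat} give
\begin{equation}\label{CS}
\Big\|\sum_jK^{B,r}_j*g_j\Big\|_2^2\le C2^{-2rn}\sum_j\int|\widehat{g_j}(\xi)|^2\prod_{i\in B}|\zeta_i|\prod_{i=1}^n(1+|\zeta_i|)^{-4}\,d\xi,
\end{equation}
where $\zeta$ depends on $j$ as in Lemma \ref{kernel}.

Suppose that $g\in L^2(\R)$ is a series of Haar functions of intervals of length $2^l$. Then $|\widehat g(\xi)|\le C2^{l/2}\theta(2^l\xi)|q(2^l\xi)|$, where $q$ has period $1$ and $\int_0^1|q|^2=\|g\|_2^2$. For $\tau\in\{-2,1/2\}$ the sum $\sum_{z\in\Z}|s+z|^\tau\theta(s+z)^2$ is bounded in $s\notin\Z$. Hence
\begin{equation}\label{haar}
\int_\R|2^l\xi|^\tau|\widehat g(\xi)|^2d\xi\le C\|g\|_2^2,\qquad\tau\in\{-2,1/2\}.
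\end{equation}
We bound the $i$-th factor of the weight in \eqref{CS} by $|\zeta_i|^{-2}$ if $\nu_i<0$, by $1$ if $\nu_i=0$, and by $|\zeta_i|^{1/2}$ if $\nu_i>0$. The last case occurs only for $i\in B$. Applying \eqref{haar} in one variable at a time, we see that the integral in \eqref{CS} is at most $C2^{-2|\nu^-|-|\nu^+|/2}\|g_j\|_2^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th3}]
Let $f\in L_c^\infty$. By Lemma \ref{L2}, the series \eqref{Tsum} converges absolutely in $L^2$. Fix $B$, $r$ and $\nu$. Let $\cR_j$ be the family of dyadic rectangles whose $i$-th side is $2^l$, where $l$ is the subscript of the operator that defines $V_i$. If $R\in\cR_j$, then $W^\nu_j$ commutes with multiplication by $\chi_R$, and $|W^\nu_jf|$ takes a constant value $a_R$ on $R$. For $\cG\subset\cR=\bigcup_j\cR_j$ we put
$$u_\cG=\sum_jK^{B,r}_j*\Big(\sum_{R\in\cG\cap\cR_j}\chi_RW^\nu_jf\Big).$$
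Then $u_\cR=T_{B,r,\nu}f$. Condition (a) of Lemma \ref{CZ} holds by Lemma \ref{L2}. Condition (b) holds with $\kappa_i=C2^{r+\nu_i^-}$, by the support property in Lemma \ref{kernel}. Thus
\begin{equation}\label{gain}
\sigma\kappa^{1/2}\le C\epsilon_{r,\nu}^2,\qquad\epsilon_{r,\nu}=2^{-r/4-|\nu|/8}.
\end{equation}

In the present case $G=(\sum_j|W^\nu_jf|^2)^{1/2}$. We expand each difference $V_i$ with $i\notin B$ into two averages. Then $W^\nu_j$ becomes a signed sum of at most $2^{n-k}$ operators
$$\Delta^B_{j+\mu|_B}\prod_{i\notin B}E^i_{m_i(t(B,j))+\mu_i},$$
where the vectors $\mu\in\Z^n$ do not depend on $j$. This is the operator $D^B_{j+\mu|_B}$ corresponding to the generic vector $c+\mu$. So $G$ is at most a sum of $2^{n-k}$ square functions $Sf$, formed with different generic vectors. Recall that our estimates for $S$ are uniform in these vectors.

(i) By Lemma \ref{CZ}, \eqref{gain} and Proposition \ref{Lp},
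$$\|T_{B,r,\nu}f\|_p\le C\epsilon_{r,\nu}^2(p-1)^{-k}\|f\|_p,\qquad1<p\le3/2 .$$
Summing, we obtain the estimate for $p\le3/2$. The adjoint of $T$ is an operator of the same kind, which gives the range $p\ge3$. The remaining values of $p$ follow by interpolation. The proof of \eqref{yano} in Section 4 used only these bounds and sublinearity, so it applies to $T$.

(ii) Write $\Theta=\Theta_{k-1}$, and note that $\kappa\Theta(y)\le\Theta(\kappa y)$. We use Lemma \ref{CZ} with $\beta=\epsilon_{r,\nu}\alpha\kappa^{1/2}/\sigma$, and then Proposition \ref{weak} and \eqref{gain}:
$$|\{|T_{B,r,\nu}f|>\epsilon_{r,\nu}\alpha\}|\le C\kappa\int\Theta\Big(\frac{|f|}\beta\Big)\le C\int\Theta\Big(\frac{\sigma\kappa^{1/2}|f|}{\epsilon_{r,\nu}\alpha}\Big)\le C\epsilon_{r,\nu}\int\Theta\Big(\frac{|f|}\alpha\Big).$$
Since $\sum_{r,\nu}\epsilon_{r,\nu}<\infty$, we conclude that $|\{|Tf|>C\alpha\}|\le C\int\Theta(|f|/\alpha)$. This proves (ii).

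For the last assertion, let $\phi\in C_c^\infty(\R)$ be odd, nonnegative on $(0,\infty)$ and equal to $1$ on $[1/8,1]$. Take $\psi^t(x)=\prod_i\phi(x_i)$ for every $t$; then \eqref{canc} holds. When all $\gamma_i=1$, the sets of Lemma \ref{example} are $Z=[0,2^{-N})^n$ and $Z_t=\prod_i[2^{z_i-1},2^{z_i})$, where $z_i=\lfloor\lambda_i(t)\rfloor$. On $Z_t$ all the terms of the series $T\chi_Z$ are nonnegative, and for large $N$ the term with index $t$ equals $|Z|/\det\delta_t\ge4^{-n}|Z|/|Z_t|$. The arguments of Section 4 now give the lower bound as $p\to1$ and exclude weak type $L(\log L)^s$ for $s<k-1$. The lower bound as $p\to\infty$ follows by duality. For the remaining $p$ we use that the $L^p$ norm of a multiplier is at least its $L^2$ norm.
\end{proof}

\begin{Rem}
The restriction on $k$ and $n$ enters only through Proposition \ref{height}. Whenever that estimate holds for a given $\Lambda$, uniformly in $c$ and in the grids, both $M_\Lambda$ and the singular integrals associated with $\Lambda$ are of weak type $L(\log L)^{k-1}$. The argument of Section 5.1 rests on the positivity of the mixed second differences of $\Phi$. We have no substitute for it for differences of order $k\ge3$, and for this reason the case described in Remark \ref{open} is not settled here.
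\end{Rem}

\begin{thebibliography}{99}

\bibitem{AACS} P. K. Agarwal, B. Aronov, T. M. Chan and M. Sharir, \emph{On levels in arrangements of lines, segments, planes, and triangles}, Discrete Comput. Geom. 19 (1998), 315--331.

\bibitem{ABR} V. Almeida, J. J. Betancor and L. Rodr\'{\i}guez-Mesa, \emph{Anisotropic Hardy-Lorentz spaces with variable exponents}, Canad. J. Math. 69 (2017), 1219--1273.

\bibitem{CF} S.-Y. A. Chang and R. Fefferman, \emph{The Calder\'on-Zygmund decomposition on product domains}, Amer. J. Math. 104 (1982), 455--468.

\bibitem{Co} A. C\'ordoba, \emph{Maximal functions, covering lemmas and Fourier multipliers}, Proc. Sympos. Pure Math. 35, Part 1, Amer. Math. Soc., 1979, 29--50.

\bibitem{FP} R. Fefferman and J. Pipher, \emph{Multiparameter operators and sharp weighted inequalities}, Amer. J. Math. 119 (1997), 337--369.

\bibitem{HLMV} T. Hyt\"onen, K. Li, H. Martikainen and E. Vuorinen, \emph{Multiresolution analysis and Zygmund dilations}, arXiv preprint, 2022.

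\bibitem{JMZ} B. Jessen, J. Marcinkiewicz and A. Zygmund, \emph{Note on the differentiability of multiple integrals}, Fund. Math. 25 (1935), 217--234.

\bibitem{LO} R. Lata{\l}a and K. Oleszkiewicz, \emph{Between Sobolev and Poincar\'e}, Geometric Aspects of Functional Analysis, Lecture Notes in Math. 1745, Springer, 2000, 147--168.

\bibitem{La} J. Lawrence, \emph{Polytope volume computation}, Math. Comp. 57 (1991), 259--271.

\bibitem{Ma} H. Martikainen, \emph{The Zygmund conjecture and the geometry of multiparameter maximal operators}, arXiv:2609.23895.

\bibitem{Re} G. Rey, \emph{Another counterexample to Zygmund's conjecture}, Proc. Amer. Math. Soc. 148 (2020), 5269--5275.

\bibitem{RS} F. Ricci and E. M. Stein, \emph{Multiparameter singular integrals and maximal functions}, Ann. Inst. Fourier 42 (1992), 637--670.

\bibitem{So} F. Soria, \emph{Examples and counterexamples to a conjecture in the theory of differentiation of integrals}, Ann. of Math. 123 (1986), 1--9.

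\bibitem{St} E. M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.

\bibitem{Va} A. N. Varchenko, \emph{Combinatorics and topology of the disposition of affine hyperplanes in real space}, Funct. Anal. Appl. 21 (1987), 9--19.

\bibitem{Ya} S. Yano, \emph{Notes on Fourier analysis (XXIX): An extrapolation theorem}, J. Math. Soc. Japan 3 (1951), 296--305.

\bibitem{Zy} A. Zygmund, \emph{A note on the differentiability of integrals}, Colloq. Math. 16 (1967), 199--204.

\end{thebibliography}

\end{document}
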